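# Doubly exponential Gröbner bases over ℤ and the word problem for commutative rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every monomial order, the reduced strong Gröbner basis of an ideal or module over $\mathbb Z[x_1,\dots,x_n]$ has doubly exponential size and can be computed in doubly exponential time. For fixed $n$ the algorithm runs in polynomial time. The previous general analysis gave bounds of Ackermann type. The proof rests on a product formula for leading coefficients, which takes the role that the Hilbert function has over a field. We also show that ideal membership over $\mathbb Z$, the uniform word problem for commutative rings, is complete for the class of problems reducible in exponential space to divisibility of integer gcds.

## 1. Introduction

Kapur [K] computes the congruence closure of ground equations as a canonical rewrite system. In his richest case, commutative rings, that system is a Gröbner basis over $\mathbb Z$ in the sense of [KK]; see [K, §11]. Termination in this framework rests on Dickson's lemma, which gives no useful bound. This leaves two basic questions: how large is the canonical system, and how hard is the word problem?

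### Previous results

Over a field both answers are known. Gröbner bases have at most doubly exponential degree (Dubé [D]), and this is unavoidable [MM, Hu]. Ideal membership over $\mathbb Q$ is EXPSPACE-complete [MM, M].

Over $\mathbb Z$, let $d$ bound the degrees of the input and $h$ the bit length of its coefficients.

- Gallo and Mishra [GM] analysed Buchberger's algorithm. Their bounds lie at level $4n+8$ of the Wainer hierarchy, so they grow like Ackermann's function in $n$.
- Aschenbrenner [A] avoided Gröbner bases. He proved the degree bounds $(2d)^{2^{O(n\log(n+1))}}$ for syzygies and $(2d)^{2^{O(n\log(n+1))}}(h+1)$ for membership certificates. See [N] for a recent extension to $S$-integers and [MU] for algorithmic consequences.
- Jing, Yuan and Gao [JYG] computed Gröbner bases in polynomial time for $n=1$. The case $n=0$ is the Hermite normal form [KB].
- Membership is EXPSPACE-hard [MM] and in 2-EXPTIME [A]. Aschenbrenner noted that a small-space algorithm for integer linear systems would put it in EXPSPACE.

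I know of no published elementary bound for general Gröbner bases over $\mathbb Z$.

### New results

Let $n,m,d,h\ge1$ be integers and $P=\mathbb Z[x_1,\dots,x_n]$. Let $M\subseteq P^m$ be generated by $f_1,\dots,f_s$, of degree at most $d$ and with coefficients of absolute value at most $2^h$.

**Theorem A.** There is an explicit
$$D=(2md)^{O(n^48^n)}\,h^{O(n^22^n)}\le(2mdh)^{2^{O(n)}}$$
such that the following hold for every monomial order.

1. The reduced strong Gröbner basis of $M$ has at most $D$ elements. Each has degree at most $D$ and coefficients of absolute value at most $2^D$, and equals $\sum a_jf_j$ with $\deg a_j\le D$.
2. The basis can be computed deterministically with $(sD)^{O(1)}$ bit operations and comparisons of monomials. For fixed $n$, this is polynomial in $s,m,d,h$.

In particular, ground ring equations with $\ell$ symbols have a canonical rewrite system computable in time $2^{2^{O(\ell)}}$. The doubly exponential form is optimal, because a strong Gröbner basis over $\mathbb Z$ is also a Gröbner basis over $\mathbb Q$.

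The method also brings Aschenbrenner's bounds to their optimal form.

**Theorem B.** The syzygies of $f_1,\dots,f_s$ are generated in degree at most $(2md)^{2^{n+1}}$. If $f\in M$ obeys the same bounds as the $f_j$, then $f=\sum a_jf_j$ with $\deg a_j\le(2md)^{2^{O(n)}}h$.

Let GCDDIV be the following problem: given two lists of nonnegative integers in binary, does the gcd of the first divide the gcd of the second? Let $\mathcal G$ be the class of languages that reduce to GCDDIV by a deterministic transducer using work space $2^{\mathrm{poly}}$. The write-only output may have doubly exponential length. Clearly $\mathrm{EXPSPACE}\subseteq\mathcal G\subseteq2\text{-EXPTIME}$.

**Theorem C.** Ideal membership over $\mathbb Z$ is $\mathcal G$-complete under polynomial-time many-one reductions. It is therefore EXPSPACE-complete if and only if $\mathcal G=\mathrm{EXPSPACE}$. This equality holds if the gcd of two integers is computable in polylogarithmic space.

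So integer gcd is exactly the obstacle to extending Mayr's theorem from $\mathbb Q$ to $\mathbb Z$. I do not decide whether $\mathcal G=\mathrm{EXPSPACE}$. I also do not claim that Buchberger's or Kapur's completion procedure meets the bound of Theorem A; the algorithm here is different.

### The idea

Over a field, degree bounds come from the Hilbert function. Over $\mathbb Z$, ranks do not see leading coefficients. For example, $(2^h,\,2x-y)$ is the unit ideal over $\mathbb Q$, yet its lexicographic basis with $x\succ y$ has all the leading terms $2^{h-k}y^k$, $0\le k\le h$.

We use instead the product $\pi(t)$ of the least leading coefficients in degree $t$. An Euler characteristic computation shows that $\log\pi(t)$ is a polynomial in $t$ beyond a threshold *independent of $h$*. Each $p$-adic valuation of $\pi(t)$ counts monomials in finitely many staircases, so a Dubé-type argument applies at every prime.

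## 2. Notation

The monomials of $P^m$ are the $x^\alpha\mathbf e_i$. A *monomial order* is a total order on them that is preserved by multiplication and restricts to the same monomial order of $P$ on each component.

For a subgroup $L\subseteq P^m$ and a monomial $u$, consider the elements of $L$ that involve only monomials $\preceq u$. Their coefficients at $u$ form a subgroup of $\mathbb Z$. Let $c_L(u)\ge0$ be its generator. Write $c=c_M$; then $c(x_ju)\mid c(u)$.

A vector is *normal* if its coefficient at each $v$ with $c(v)\ne0$ lies in $[0,c(v))$. A monomial $u$ is a *corner* if $c(u)\ne0$ and $c(u)\ne c(u/x_j)$ for every $x_j$ dividing $u$. The *reduced strong Gröbner basis* contains, for each corner $u$, the unique $g_u\in M$ such that $g_u-c(u)u$ is normal.

Now let $L$ lie in the span $\mathbb Z^w$ of $w$ monomials. Its *pivots* are the $u$ with $c_L(u)\neq0$. Its *Hermite basis* contains, for each pivot $u$, the unique element of $L$ with leading term $c_L(u)u$ whose coefficient at every other pivot $v$ lies in $[0,c_L(v))$. This basis is computable in polynomial time [KB].

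**Lemma 1.** Let $L\subseteq\mathbb Z^w$ be generated by vectors with entries bounded by $2^h$. Let $\pi$ be the product of the nonzero $c_L(u)$. Then $\pi\le2^{hw^2}$ and $\pi\cdot(\mathbb QL\cap\mathbb Z^w)\subseteq L$. The Hermite basis has entries bounded by $2^{3hw^2}$.

*Proof.* All minors of the generators are bounded by $(w2^h)^w\le2^{hw^2}$. Projection to the pivot coordinates is injective on $\mathbb QL$ and maps $L$ onto a subgroup of index $\pi$. This gives the inclusion, and shows that $\pi$ divides a nonzero minor.

By Cramer's rule, each coordinate of a vector in $\mathbb QL$ is a combination of its pivot coordinates, with quotients of minors as coefficients. The pivot coordinates of a Hermite basis vector are at most $\pi$. So its entries are at most $w2^{2hw^2}\le 2^{3hw^2}$. ∎

A function of exponent vectors or of monomials is *$b$-determined* if its value is unchanged when each exponent $\alpha_i$ is truncated to $\min(\alpha_i,b)$. A set is $b$-determined if its indicator function is. Finally, $\nabla H(t)=H(t)-H(t-1)$.

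## 3. Exactness of the Koszul complex

Let $Q$ be a graded module over a polynomial ring in $x_1,\dots,x_N$. The degree $t$ part $K(Q)_t$ of its Koszul complex has terms and differential
$$\bigoplus_{\sigma\subseteq\{1,\dots,N\},\ |\sigma|=j}Q_{t-j}\,\varepsilon_\sigma,\qquad \partial(f\varepsilon_\sigma)=\sum_{i\in\sigma}\pm x_if\,\varepsilon_{\sigma\setminus i}.$$
Write $H_j(Q)_t$ for its homology, and put $\operatorname{reg}Q=\sup\{t-j:H_j(Q)_t\ne0\}$. This number is invariant under linear changes of variables.

The next lemma uses Hermann's method [He] with Aschenbrenner's choice of a minor of least valuation [A]. Homogeneity allows a linear substitution in place of his Weierstrass preparation.

**Lemma 2.** Let $V$ be a discrete valuation ring with infinite residue field, and let $R=V[x_1,\dots,x_N]$. Let $Q$ be a submodule of a graded free $R$-module of rank at most $m$, whose basis vectors may have any degrees. Suppose $Q$ is generated by homogeneous elements $a_1,\dots,a_s$ of degree at most $g$, whose coordinates are polynomials of degree at most $d$. Then
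$$\operatorname{reg}Q\le g+\tfrac12\sum_{k=0}^{N-1}(2md)^{2^k}.$$

*Proof.* We use induction on $N$. The cases $N=0$ and $Q=0$ are immediate. Put $B=md$, and let $r$ be the rank of the matrix with columns $a_j$.

Choose an $r\times r$ minor whose content has least valuation, say on the columns $a_1,\dots,a_r$. Cramer's rule, divided by this content, gives
$$\Delta a_j=\sum_{i\le r}\Delta_{ij}a_i\qquad(j>r).\tag{1}$$
Here $\Delta_{ij}\in R$ has degree at most $B$, and $\Delta$ is a primitive form of degree $\delta\le B$. The residue field is infinite. So after a substitution $x_i\mapsto x_i+\lambda_ix_N$ $(i<N)$ and scaling by a unit, $\Delta$ is monic of degree $\delta$ in $x_N$.

Let $R'=V[x_1,\dots,x_{N-1}]$. Define
$$Q_0=\bigoplus_{i\le r}R\,x_N^Ba_i,\qquad Q_1=\sum_{i\le r,\ k<B}R'x_N^ka_i+\sum_{j>r,\ k<\delta}R'x_N^ka_j.$$
Division by $\Delta$, together with (1), shows that $Q=Q_0+Q_1$.

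This sum is direct. Suppose $\sum_j y_ja_j=0$ with $\deg_{x_N}y_j<\delta$ for $j>r$. By (1) and the independence of $a_1,\dots,a_r$, we have $\Delta y_i=-\sum_{j>r}\Delta_{ij}y_j$ for $i\le r$. Hence $\deg_{x_N}y_i<B$, so the relation has no part in $Q_0$. Thus $Q/Q_0\cong Q_1$ as graded $R'$-modules.

The module $Q_1$ lies in the free $R'$-module with basis $x_N^k\mathbf e_i$, $k<B+d$. Its rank is at most $m'=2m^2d$, and $2m'd=(2md)^2$. The generators of $Q_1$ have degree at most $g+B$, and their coordinates have degree at most $d$. By induction, $\operatorname{reg}_{R'}Q_1$ satisfies the asserted bound.

The Koszul complex over $R$ is the mapping cone of $x_N$ on the Koszul complex over $R'$. Therefore $\operatorname{reg}_R(Q/Q_0)\le\operatorname{reg}_{R'}Q_1$. Also $\operatorname{reg}Q_0\le g+B$, since $Q_0$ is free. The long exact homology sequence finishes the proof. ∎

From now on $N\ge2$, $S=\mathbb Z[x_1,\dots,x_N]$, and
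$$T_0=(2md)^{2^N}.$$

**Proposition 3.** If $Q\subseteq S^m$ is generated by homogeneous vectors of degree $d$, then $K(Q)_t$ is exact for $t>T_0$.

*Proof.* For each prime $p$, the ring $V=\mathbb Z[y]_{(p)}$ is a discrete valuation ring with residue field $\mathbb F_p(y)$. It is faithfully flat over $\mathbb Z_{(p)}$. Lemma 2, applied to $Q\otimes V$, shows that $H_j(Q)_t\otimes\mathbb Z_{(p)}=0$ for $t>N+d+(2md)^{2^{N-1}}$. This threshold is at most $T_0$, and $p$ was arbitrary. ∎

## 4. Staircases

A *staircase* is a downward closed subset of $\mathbb N^N$. The next lemma adapts Dubé's cone decompositions [D] to a family of staircases for which only the total counting function is known.

**Lemma 4.** Let $U_1,\dots,U_E$ be staircases, and let $H(t)=\sum_i\#\{\alpha\in U_i:|\alpha|=t\}$. Suppose $\nabla^NH(t)=0$ for all $t>T$, where $T\ge1$ is an integer. Then every $U_i$ is $b$-determined for
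$$b=\big(E(4T)^{2N}\big)^{2^N}.$$

*Proof.* A *cone* is a set $C=a+\mathbb N^Y$, where $Y$ is a set of coordinates. Put $\dim C=|Y|$ and $\deg C=|a|$.

*Claim.* Every staircase $U$ is a finite disjoint union of cones, such that each cone $C$ has degree less than the number of cones of dimension at least $\dim C$.

We use induction on the sum of the degrees of the minimal non-elements, for all ambient coordinate sets at once. The claim is clear if $U$ is empty or is everything. Otherwise choose $Y$ of maximum size with $\mathbb N^Y\subseteq U$. Choose $i\notin Y$ in the support of some minimal non-element. With $1_i$ the unit vector,
$$U=U'\sqcup(1_i+U''),\qquad U'=\{\alpha\in U:\alpha_i=0\},\quad U''=\{\alpha:\alpha+1_i\in U\}.$$
Induction applies to $U''$, and to $U'$ with coordinate $i$ omitted. Since $U'\supseteq\mathbb N^Y$, counting points shows that its decomposition has a cone of dimension at least $|Y|$. Every cone in $U''$ has dimension at most $|Y|$. So for a cone of $U''$, the shift raises its degree by one, while the count rises by at least one. This proves the claim.

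Pool the cones of all the $U_i$. Let $b_k$ be the number of cones of dimension at least $k$, so that $\deg C<b_{\dim C}$. We have
$$\sum_C\frac{z^{\deg C}}{(1-z)^{\dim C}}=\sum_tH(t)z^t=\frac{\sum_{t=0}^T\nabla^NH(t)\,z^t}{(1-z)^N}.$$
For $0\le k\le N$, let $\lambda_k$ be the coefficient of $(1-z)^{-k}$ in the expansion at $z=1$. Since $|\nabla^NH(t)|\le2^NE(T+1)^{N-1}$ for $t\le T$, the right side gives $|\lambda_k|\le A:=E(2T)^{2N}$. The left side gives
$$\lambda_k=\sum_{\dim C\ge k}(-1)^{\dim C-k}\binom{\deg C}{\dim C-k}.$$
Each cone of dimension exactly $k$ contributes $1$. Hence $b_N\le A$, and for $k<N$,
$$b_k\le A+b_{k+1}+\sum_{l>k}b_l^{\,l-k+1}.\tag{2}$$

Put $X=(N+2)A\le E(4T)^{2N}$. Downward induction gives $b_k\le X^{2^{N-k}}/(N+2)$. Indeed, the right side of (2) has at most $N+2$ terms. Each is at most $X^{2^{N-k}}/(N+2)^2$, because $A\le A^2$, $b_{k+1}\le b_{k+1}^2$ and $2\le l-k+1\le2^{l-k}$.

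So every cone has degree less than $b_0\le b$, and such a cone is $b$-determined. ∎

## 5. The product formula

Fix a monomial order on $S^m$ and a graded submodule $Q\subseteq S^m$. In this section $c=c_Q$. Define
$$\pi(t)=\prod_{\deg u=t,\ c(u)\ne0}c(u).$$

**Proposition 5.** Suppose the set $\{u:c(u)=0\}$ is $b$-determined, $t>Nb$, and $K(Q)_t$ is exact. Then
$$\prod_{j=0}^N\pi(t-j)^{(-1)^j\binom Nj}=1.$$

*Proof.* For a bounded complex of abelian groups with finite homology, put $\chi=\prod_j|H_j|^{(-1)^j}$. This is multiplicative in short exact sequences. For a complex of finite groups, it equals the alternating product of their orders.

Write $x^\sigma=\prod_{i\in\sigma}x_i$. For each monomial $u$ of degree $t$, consider the elements $f\varepsilon_\sigma$ such that all monomials of $x^\sigma f$ are $\preceq u$. They span a subcomplex, and these subcomplexes form a finite filtration of $K(Q)_t$.

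Taking the coefficient of $u$ in $x^\sigma f$ identifies the quotient at $u$ with
$$C(u)=\bigoplus_{\sigma\in\Sigma(u)}c(u/x^\sigma)\,\mathbb Z\,\varepsilon_\sigma,\qquad\Sigma(u)=\{\sigma:x^\sigma\mid u,\ c(u/x^\sigma)\ne0\}.$$
The differential is the simplicial boundary. The family $\Sigma(u)$ is closed under subsets; it is the familiar upper Koszul simplicial complex. So $C(u)$ is a subcomplex of finite index in $C'(u)=\bigoplus_{\sigma\in\Sigma(u)}\mathbb Z\varepsilon_\sigma$.

Since $t>Nb$, some $x_i$ has exponent greater than $b$ in $u$. For $i\notin\sigma$ it follows that $\sigma\in\Sigma(u)$ if and only if $\sigma\cup\{i\}\in\Sigma(u)$. Thus $C'(u)$ is the mapping cone of an identity map, and is exact over $\mathbb Z$. Therefore $C(u)$ has finite homology, and
$$\chi(C(u))^{-1}=\chi\big(C'(u)/C(u)\big)=\prod_{\sigma\in\Sigma(u)}c(u/x^\sigma)^{(-1)^{|\sigma|}}.$$

Multiply over all $u$ of degree $t$. The left side becomes $\chi(K(Q)_t)^{-1}=1$. On the right, for fixed $\sigma$, the monomial $u/x^\sigma$ runs once through all $v$ of degree $t-|\sigma|$ with $c(v)\neq0$. ∎

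**Proposition 6.** Let $Q\subseteq S^m$ be generated by homogeneous vectors of degree $d$ with coefficients bounded by $2^h$. Then $c$ is $b$-determined for an explicit $b$ with
$$Nb\le D_1:=h^{2^N}(2md)^{25N^28^N}.$$

*Proof. Step 1: the zeros of $c$.* The $m$ sets $\{\alpha:c(x^\alpha\mathbf e_i)=0\}$ are staircases. Their total counting function is
$$H(t)=\operatorname{rank}(S^m)_t-\operatorname{rank}Q_t.$$
Taking ranks in Proposition 3 gives $\nabla^NH(t)=0$ for $t>T_0$. By Lemma 4, the zero set of $c$ is $b'$-determined, where $b'=(m(4T_0)^{2N})^{2^N}$. Since $4,m,N\le T_0$,
$$Nb'\le T_1:=T_0^{5N2^N}=(2md)^{5N4^N}.$$

*Step 2: the size of $c$.* Let $c(u)\ne0$, and let $u'$ be the truncation of $u$ at $b'$. Then $c(u')\ne0$, $c(u)\mid c(u')$, and $\deg u'\le T_1$. There are at most $m(T_1+1)^{N-1}\le T_1^N$ monomials of degree $\deg u'$. Lemma 1, applied to that graded piece of $Q$, gives
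$$c(u)\le2^E,\qquad E:=hT_1^{2N}.$$

*Step 3: one prime at a time.* Fix a prime $p$. The $mE$ sets
$$U_{i,k}=\{\alpha:p^k\mid c(x^\alpha\mathbf e_i)\}\qquad(1\le i\le m,\ 1\le k\le E)$$
are staircases. By Step 2, their total counting function is $E\,H(t)+v_p(\pi(t))$. By Step 1 and Propositions 3 and 5, its $N$-th difference vanishes for $t>T_1$. By Lemma 4, all $U_{i,k}$ are $b$-determined for
$$b=\big(mE(4T_1)^{2N}\big)^{2^N}.$$

This $b$ is independent of $p$, and $b\ge b'$. So truncation at $b$ preserves both the vanishing of $c$ and all valuations of its nonzero values. Finally, $Nb\le(hT_1^{5N})^{2^N}=D_1$. ∎

## 6. Proof of Theorem A

**Homogenization.** Put $N=n+1$. Let $Q\subseteq S^m$ be generated by the vectors $x_N^df_j(x_1/x_N,\dots,x_n/x_N)$. Order the monomials of $S^m$ first by degree, and then by their images under $x_N=1$. Setting $x_N=1$ identifies $Q_t$ with
$$L_t=\operatorname{span}_{\mathbb Z}\{x^\alpha f_j:|\alpha|\le t-d\}\subseteq M.$$
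Thus $c_{L_t}(u)=c_Q(x_N^{t-\deg u}u)$ for $t\ge\deg u$. The $L_t$ increase to $M$. With $b$ from Proposition 6 and $c=c_M$, it follows that $c(u)=c_Q(x_N^bu)$.

Hence $c$ is $b$-determined. In particular, every corner lies in the *box* of monomials with all exponents at most $b$. For each $u$ in the box with $c(u)\ne0$, there is $y_u\in L_{D_1}$ with leading term $c(u)u$, because $\deg u+b\le Nb\le D_1$.

**Reducing the tails.** Let $u$ be a corner. We obtain $g_u$ from $y_u$ by repeating the following operation. Take the largest monomial $v\prec u$ whose coefficient violates normality, and let $\bar v$ be its truncation at $b$. Correct the coefficient by subtracting an integer multiple of $(v/\bar v)y_{\bar v}$. This terminates because $\prec$ is a well-order.

Every monomial that appears is reached from $u$ by *steps* $x^\gamma a\to x^\gamma a'$, where $a'\prec a$ are monomials of degree at most $D_1$. We bound its degree with a weight vector, as is done over fields in [KM].

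Extend the order on exponents to the group $\mathbb Z^n$, and let
$$\Gamma=\{\gamma\in\mathbb Z^n:\gamma\succ0,\ \|\gamma\|_\infty\le mD_1\}.$$
No nontrivial nonnegative integer combination of elements of $\Gamma$ vanishes. By Farkas' lemma, the polyhedron $\{\omega:\omega\cdot\gamma\ge1\text{ for all }\gamma\in\Gamma\}$ is nonempty. As $\Gamma$ contains the unit vectors, the polyhedron has a vertex $\omega$. Cramer's rule gives
$$1\le\omega_i\le W:=n!\,(mD_1)^n.$$

Consider a nonempty sequence of at most $m$ steps that forms a closed walk on the components $\mathbf e_i$. After multiplication by suitable monomials, these steps form a descending chain that starts and ends in one component. Their total change of exponent therefore lies in $-\Gamma$, and has negative weight.

From any sequence of steps, we can delete such closed walks until fewer than $m$ steps remain. Each remaining step adds weight at most $WD_1$, and $u$ has weight at most $WD_1$. So every monomial that appears has weight, and hence degree, at most $mWD_1$. Consequently
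$$g_u\in L_{(mW+1)D_1}\subseteq L:=L_{D_2},\qquad D_2:=D_1^{N+1}.$$

**The algorithm and the coefficients.** The lattice $L$ lies in the span of $w\le D_2^N$ monomials, and $c_L=c$ on the box. For every pivot $v$ of $L$ we have $0<c(v)\le c_L(v)$. Therefore $g_u$ is the Hermite basis vector of $L$ with pivot $u$.

The algorithm lists the at most $sw$ generators of $L$, sorts the monomials, and computes the Hermite basis. It reads off $c$ on the box and outputs the vectors whose pivots are corners.

There are at most $w$ such vectors, and they lie in $L_{D_2}$. By Lemma 1, their entries are bounded by $2^{3hw^2}$. So both parts of Theorem A hold with
$$D=D_2^{2N+1}=D_1^{(N+1)(2N+1)}.\qquad∎$$

## 7. Proof of Theorem B

Keep $Q$ and $L_t$ from Section 6, and write $0\to Z\to G\to Q\to0$ with $G=S(-d)^s$. In the exact sequence
$$H_1(Q)_t\to H_0(Z)_t\to H_0(G)_t,$$
both outer terms vanish for $t>T_0$. So $Z$ is generated in degrees at most $T_0$. Every syzygy of the $f_j$ is the dehomogenization of an element of $Z$. This proves the first assertion.

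The second follows by Aschenbrenner's local-global argument. Apply the first assertion to $(f_1,\dots,f_s,f)$, and let $a_1,\dots,a_l$ be the last coordinates of the generating syzygies. Then $\deg a_i\le T_0$ and $a_if\in L_{T_0}$. Since $f\in M$, the $a_i$ generate the unit ideal.

By Hermann's theorem (see [A, Introduction]), over any field we can write $1=\sum b_ia_i$ with $\deg b_i\le(2T_0)^{2^n}$. Put $T=T_0+(2T_0)^{2^n}$ and $w=m(T+1)^n$.

- Over $\mathbb Q$ we get $f\in\mathbb QL_T$. By Lemma 1, $\delta f\in L_T$ for some integer $1\le\delta\le2^{hw^2}$.
- Over $\mathbb F_p$ we get $(1-py)f\in L_T$ for some $y\in P$ of degree at most $T$.

Write $\delta=p^\nu\delta'$ with $p\nmid\delta'$, and put $t=(hw^2+1)T$. Since $\nu\le hw^2$,
$$\delta'f=\delta'\big(1-(py)^\nu\big)f+y^\nu\delta f\in L_t.$$
Thus the ideal $\{a\in\mathbb Z:af\in L_t\}$ lies in no $p\mathbb Z$. Hence $f\in L_t$, and $t\le(2md)^{2^{O(n)}}h$. ∎

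## 8. Proof of Theorem C

Polynomials are given as lists of terms with binary coefficients and exponents. Ground ring equations reduce to this form by naming subterms, as in [K]. The hard instances below have bounded degrees and coefficients, so the theorem holds for either encoding. Space-bounded transducers are composed in the usual way, by recomputing intermediate bits on demand.

### 8.1 Upper bound

By Theorem B, membership is equivalent to $f\in L_t$ for a doubly exponential $t$. This is an integer linear system $A\xi=y$, which a transducer can write using exponential space. It remains to reduce such systems to GCDDIV in space polylogarithmic in their size. Ranks over $\mathbb Q$ and determinants over $\mathbb Z[\tau]$ are computable in uniform NC [Be, Mu], and hence in polylogarithmic space.

If $\operatorname{rank}[A\mid y]>\operatorname{rank}A$, the answer is no. If both ranks are zero, it is yes. Otherwise delete every equation that depends on earlier ones, so that $A$ is an $r\times k$ matrix of rank $r$.

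Let $\iota(A)$ be the index of the column lattice of $A$ in $\mathbb Z^r$. The system is solvable if and only if $\iota(A)\mid\iota([A\mid y])$. The next lemma, which uses the rank extractor of Gabizon and Raz [GR], completes the reduction.

**Lemma 7.** Let $W=(\tau^{ij})_{1\le i\le k,\,1\le j\le r}$. Then $\iota(A)$ is the gcd of the coefficients of $\det(AW)\in\mathbb Z[\tau]$.

*Proof.* Write $A=BA_0$, where $B$ is a basis matrix of the column lattice. Then $|\det B|=\iota(A)$, and $A_0:\mathbb Z^k\to\mathbb Z^r$ is onto.

Modulo any prime $p$, row operations make the last nonzero entries of the rows of $A_0$ occur in positions $i_1<\dots<i_r$. Entry $(l,j)$ of $A_0W$ then has degree $i_lj$. By the rearrangement inequality, the diagonal term of the determinant has larger degree than every other term. So $\det(A_0W)$ is nonzero modulo every $p$, and is therefore primitive. ∎

### 8.2 Weighted counter programs

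A *program* has finitely many states and finitely many counters, with values in $\{0,\dots,e\}$. A *configuration* $(q,v)$ consists of a state and a vector of counter values. Each state $q$, other than a final state $\mathsf{acc}$, has one instruction of one of these forms:

- increment or decrement counter $i$, and go to $q'$;
- go to $q'$ if counter $i$ is zero, and to $q''$ otherwise;
- branch, written $q=\sum_l\lambda_lq_l$ with $\lambda_l\in\mathbb Z[z]$. The sum may be empty.

Suppose the configuration graph is acyclic. Define $\operatorname{val}(q,v)\in\mathbb Z[z]$ recursively. It is $1$ at $\mathsf{acc}$, and $0$ if the instruction would take a counter out of range. At a branch it is $\sum\lambda_l\operatorname{val}(q_l,v)$. Otherwise it is the value of the successor.

Fix a language in $\mathcal G$ and an input word. Let $(a_1,\dots,a_\mu;\,b_1,\dots,b_\nu)$ be the output of the transducer.

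**Lemma 8.** In polynomial time one can construct $k$ in unary and a program with $e=2^{2^k}$, with acyclic configuration graph and states $q_a,q_b$, such that:

1. as $v$ varies, $\operatorname{val}(q_a,v)$ takes exactly the values $a_1,\dots,a_\mu$ and possibly $0$;
2. $\operatorname{val}(q_b,0)=\sum_jb_jz^{j-1}$;
3. paths from these configurations never take a counter out of range, and reach $\mathsf{acc}$ only with all counters zero.

*Proof.* We may assume that the transducer writes numbers with the least significant bit first. Hard-wire the input and encode the work tapes as counters in the standard way [FMR]. The simulation has doubly exponential running time and counter values.

To *read* a number, continue the simulation and branch at each output bit $\beta$ by
$$q=\beta\,q_{\rm clear}+2\,q_{\rm continue}.$$
At the end of the number, use the empty branch. From $q_{\rm clear}$, the program empties all counters and enters $\mathsf{acc}$. The value of this routine is the number read.

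From $q_a$, first empty all counters except an index counter. Then simulate the transducer, skip as many numbers as the index specifies, and read the next one. Use the empty branch if the first list is exhausted.

From $q_b$, simulate the transducer. At the start of each number in the second list, branch by $q=q_{\rm read}+z\,q_{\rm skip}$. At the end of the list, use the empty branch.

Finally, precede every instruction outside the two emptying routines by an increment of a clock counter. The clock is decremented only in those routines. Control passes from the initial emptying routine to the main part, then to the final emptying routine, and never back. The clock increases in the main part, and the emptying loops only decrease counters. So the whole configuration graph is acyclic, including its unreachable part.

A polynomially large $k$ makes $e$ exceed the list lengths and all values of the clock and simulation counters after the initial emptying. This gives 1–3. ∎

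### 8.3 Hardness

We use the following result of Mayr and Meyer [MM, Lemmas 6 and 8].

> For $e=2^{2^k}$, one can construct in time polynomial in $k$ a commutative semigroup presentation with relations of bounded degree and distinct generators $\mathsf S,\mathsf F,\mathsf C,\mathsf B$, among others, such that $\mathsf{SC}\sim\mathsf{FCB}^e$. These are the only two monomials in their congruence class that are divisible by $\mathsf S$ or $\mathsf F$.

Add a new variable $\mathsf A$. For $0\le j\le e$, let
$$\Omega_j=\{\mathsf A^j\omega:\omega\sim\mathsf{FCB}^{e-j}\}.$$
Here $\omega\mathsf B^j\sim\mathsf{SC}$. So a member of $\Omega_j$ has the following properties:

(∗) It is divisible by $\mathsf A$ exactly when $j>0$. If it is divisible by $\mathsf S$, then $j=0$. If it is divisible by $\mathsf F$, then it equals $\mathsf A^j\mathsf{FCB}^{e-j}$.

Take the program of Lemma 8. Form the polynomial ring over $\mathbb Z[z]$ with one variable for each state and one copy of the above variables for each counter. Let $I$ be generated by the state variable $q_a$, the binomials of each copy of the presentation, and the following polynomials.

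| Instruction at $q$ | Generators |
|---|---|
| increment $i$ | $\mathsf F_i(q\mathsf B_i-q'\mathsf A_i)$ |
| decrement $i$ | $\mathsf F_i(q\mathsf A_i-q'\mathsf B_i)$ |
| test $i$ | $(q-q')\mathsf S_i$ and $(q-q'')\mathsf A_i$ |
| branch | $q-\sum_l\lambda_lq_l$ |

A monomial *encodes* $(q,v)$ if it equals $q\prod_i\omega_i$, with $\omega_i$ in the $i$-th copy of $\Omega_{v_i}$. The monomial $f=q_b\prod_i\mathsf S_i\mathsf C_i$ encodes $(q_b,0)$. Put $g=\gcd(a_1,\dots,a_\mu)$. We claim that
$$f\in I\iff g\mid b_j\text{ for all }j.$$

*Suppose $f\in I$.* Define a $\mathbb Z[z]$-linear map $\varphi$ to $\mathbb Z[z]$. It sends each encoding of a configuration to the value of that configuration. It sends every other monomial in the variables different from $z$ to $0$.

Multiply a generator other than $q_a$ by such a monomial. By (∗), either none of the resulting monomials is an encoding, or all of them are. In the second case they encode a single configuration, for a semigroup relation, or a configuration and its successors, for an instruction. For example, the two terms of an increment generator must have counter factors $\mathsf A^j\mathsf{FCB}^{e-j}$ and $\mathsf A^{j+1}\mathsf{FCB}^{e-j-1}$, with $0\le j<e$.

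In every case the product is killed by $\varphi$, by the definition of $\operatorname{val}$. Multiples of $q_a$ map into $g\mathbb Z[z]$, by Lemma 8(1). Hence $\varphi(f)=\sum b_jz^{j-1}$ lies in $g\mathbb Z[z]$, so $g$ divides every $b_j$.

*Suppose $g$ divides every $b_j$.* Modulo $I$, all encodings of a configuration $\kappa$ have the same class $[\kappa]$. The generators give $[\kappa]=[\kappa']$ for each counter step or test from $\kappa$ to $\kappa'$, and they give the branch equations. By Lemma 8(3) and induction on the acyclic graph,
$$[\kappa]=\operatorname{val}(\kappa)\,[\mathsf{acc},0]$$
for every $\kappa$ reachable from some $(q_a,v)$ or from $(q_b,0)$.

Since $q_a\in I$, every $a_i$ annihilates $[\mathsf{acc},0]$, and so does $g$. The class of $f$ is $(\sum b_jz^{j-1})[\mathsf{acc},0]$, which is therefore zero. This proves the claim, and with it $\mathcal G$-hardness.

Finally, suppose the gcd of two integers is computable in polylogarithmic space. A balanced tree of such computations finds the gcd of a list, at the cost of a logarithmic factor in space. Then GCDDIV is decidable in polylogarithmic space, and $\mathcal G=\mathrm{EXPSPACE}$. ∎
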